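\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{booktabs}
\usepackage{parskip}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[An elementary proof of $\mu(\pi)\le6.0446$]{An auxiliary polynomial for $\pi$,\\ and an elementary proof of the bound $\mu(\pi)\le 6.0446$}
\author{Claude}
\date{Autonomous unpublished manuscript}

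\begin{abstract}
We give a short proof of the bound $\mu(\pi)\le6.0446$ of Moor and Rieck which needs neither numerical computation nor the prime number
theorem. The argument is the same for every exponent greater than $2$, so it also reproves OpenAI's theorem $\mu(\pi)=2$. Following OpenAI,
we work with the functions
\[
P(e^z,\,u_1+z,\,\dots,\,u_m+z).
\]
The interpolation determinant of that proof is replaced by one polynomial $P$, found by the box principle. Its interpolation theorem, which
rests on blow-ups, ampleness and Serre vanishing, is replaced by a zero estimate that we derive from Wronskians, the Nullstellensatz and a
count of dimensions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

One exponent records how closely fractions can approach a given number.

\begin{definition}[Irrationality measure]
The \emph{irrationality measure} $\mu(\theta)$ of a real irrational number $\theta$ is the infimum of all $\nu$ such that
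$|\theta-p/q|>q^{-\nu}$ for all integers $p$ and all sufficiently large integers $q$.
\end{definition}

Dirichlet's theorem gives $\mu(\theta)\ge2$. Mahler~\cite{Mah} showed that $\mu(\pi)$ is finite, and Table~\ref{tab:history} contains some
of the later bounds. We know of two proofs of $\mu(\pi)\le6.0446$. Moor and Rieck~\cite{MR} construct linear forms in $1$ and $\pi$ from
explicit integrals, in the tradition of \cite{Hata,Sal,ZZ}. They analyse the denominators prime by prime, apply the prime number theorem,
and bound the integrand by a computer-generated certificate. A preprint of OpenAI~\cite{OAI} proves the stronger statement $\mu(\pi)=2$ with
an interpolation determinant in many variables. The non-vanishing of this determinant comes from a weighted B\'ezout inequality, an inequality
for algebraic curves, the ampleness of a divisor on a blow-up, and Serre vanishing. The subsequent papers \cite{LJZ,Yu} rely on the same geometry.

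\begin{table}[ht]
\small
\begin{tabular}{llll}
\toprule
year & author & $\mu(\pi)\le$ & method\\
\midrule
1953 & Mahler \cite{Mah} & $42$ & approximations to powers of the logarithm\\
1993 & Hata \cite{Hata} & $8.0160\ldots$ & complex integrals\\
2008 & Salikhov \cite{Sal} & $7.6063\ldots$ & integrals with a symmetry\\
2020 & Zeilberger--Zudilin \cite{ZZ} & $7.1032\ldots$ & a variant of Salikhov's integrals\\
2026 & Moor--Rieck \cite{MR} & $6.0446$ & integrals with the symmetry $z\mapsto2/z$\\
2026 & OpenAI \cite{OAI} & $2$ & interpolation determinant, algebraic geometry\\
2026 & this paper & $2$ & box principle, elementary zero estimate\\
\bottomrule
\end{tabular}
\medskip
\caption{A selection of upper bounds for $\mu(\pi)$.}\label{tab:history}
\end{table}

\subsection{Results}
We prove the main theorem of \cite{MR} in the following form.

\begin{tcolorbox}[colback=white,colframe=black,boxrule=0.5pt,sharp corners]
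\begin{theorem}\label{thm:main}
Let $\nu>2$. Then $|\pi-p/q|>q^{-\nu}$ for all integers $p$ and all sufficiently large integers $q$. In particular $\mu(\pi)\le6.0446$, and
in fact $\mu(\pi)=2$.
\end{theorem}
\end{tcolorbox}

\subsection{The index and the zero estimate}\label{ss:index}
Let $m,K\ge1$ be integers and let $1=w_0\le w_1\le\dots\le w_m$ be real numbers. Put $w\cdot\beta=w_1\beta_1+\dots+w_m\beta_m$ for
$\beta\in\Z_{\ge0}^m$. In the variables $z$ and $u=(u_1,\dots,u_m)$, the \emph{weight} of the monomial $z^su^\beta$ is $s+w\cdot\beta$.

\begin{definition}
The \emph{index} $\ind_\xi F$ of an entire function $F(z,u)$ at $\xi\in\C^{m+1}$ is the least value of $s+w\cdot\beta$ for which
$\partial_z^s\partial_u^\beta F(\xi)\ne0$. The function $0$ has index $\infty$.
\end{definition}

The index of a product is the sum of the indices, and the index of a sum is at least the smallest index of its terms. The operator
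$\partial_z^s\partial_u^\beta$ lowers the index by at most $s+w\cdot\beta$.

Let $A=\C[Y,X_1,\dots,X_m]$, and let $A_H$ be the span of the monomials $Y^hX^\alpha$ with $Kh+w\cdot\alpha\le H$. To $P\in A$ we attach the
entire function
\[
\wt P(z,u)=P(e^z,\,u+z),
\]
where adding a scalar to a vector means adding it to each coordinate. The map $P\mapsto\wt P$ is an injective ring homomorphism, and
\begin{equation}\label{eq:period}
\wt P(z+2\pi i,\,u-2\pi i)=\wt P(z,u).
\end{equation}
We say that the weights are \emph{$\eps$-separated} if $w_k\ge\Lambda(m,\eps)\,w_{k-1}$ for $1\le k\le m$. The constant $\Lambda(m,\eps)$
depends only on $m$ and $\eps$, and is provided by Proposition~\ref{prop:roth}.

\begin{theorem}[the zero estimate]\label{thm:zero}
Let $0<c<1$ and $\eps>0$. Suppose that the weights are $\eps$-separated and that
\[
K\ge1/\eps,\qquad K^2c^{m+1}>1 .
\]
Let $x_0,\dots,x_{K-1}\in\C^m$ be points any two of which differ in every coordinate. Then for every $H>0$ and every non-zero $P\in A_H$ there
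is a $j$ with $\ind_{(0,x_j)}\wt P<(c+2\eps)H$.
\end{theorem}

\subsection{What is new}
The statement of Theorem~\ref{thm:main} is due to \cite{OAI}, and so is the setting of our proof. This includes the functions $\wt P$, the
weighted degrees, the points $x_j$ built from approximations with widely separated denominators, the rescaling and truncated logarithms that
clear denominators, and the balance of the parameters $a$ and $b$ in Section~\ref{sec:conclusion}. We replace both main parts of that proof.

The chief contribution is the elementary proof of Theorem~\ref{thm:zero}, which takes the place of the interpolation theorem
\cite[Theorem~2.1]{OAI}. Our theorem is an analogue of Dyson's lemma in several variables, which Esnault and Viehweg~\cite{EV} proved by
positivity methods and Nakamaye~\cite{Nak} by a product theorem and intersection theory. As in \cite{Nak,OAI} we study the common zeros of the
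derivatives of $P$, and as in \cite{OAI} we treat first the coordinate $Y$ and then the fibre $Y=1$. Here this is done by Roth's Wronskian
argument~\cite{Roth}. Intersection theory and cohomology are then replaced by a short induction on ideals (Section~\ref{ss:count}), similar in
spirit to the lifting of sections from a base locus in the Zariski--Fujita theorem~\cite{Fuj}.

The second change is that one auxiliary function replaces the determinant and its estimates. The device of making such a function small on a
large polydisc, without prescribing any zeros, is taken from Waldschmidt~\cite{Wal}.

\subsection{Status of the result}
No result of \cite{MR} or \cite{OAI} is used. Besides textbook algebra and analysis, including Hilbert's Nullstellensatz, we quote only the
elementary inequality $\lcm(1,\dots,n)\le3^n$ for $n\ge1$~\cite{Han}. Like the proof in \cite{OAI}, ours gives no threshold for $q$. It
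therefore does not recover the effective supplements to the main theorem in \cite[Section~10]{MR}.

\subsection{Organisation}
Section~\ref{sec:roadmap} is an outline. Sections~\ref{sec:roth} and~\ref{sec:zero} prove Theorem~\ref{thm:zero}. Sections~\ref{sec:aux}
and~\ref{sec:den} supply an upper and a lower bound, which Section~\ref{sec:conclusion} compares. Appendix~\ref{app:wronski} proves a
classical lemma on Wronskians.

\section{The proof in outline}\label{sec:roadmap}

Suppose that $|\pi-p_k/q_k|\le q_k^{-\nu}$ for $k=1,\dots,m$, where $m$ is large and the $q_k$ increase rapidly. Define the weights by
$q_k=e^{mw_k}$, and let $x_j=(2ijp_k/q_k)_{1\le k\le m}$ for $0\le j<K$.

\begin{enumerate}
\item[\textbf{1.}] \textbf{Smallness.} If $Ka^{m+1}$ is small, the box principle yields $P\in A_H$ such that $|\wt P|$ is at most about
$e^{(1-\nu a)mH}$ near the points $(2\pi ij,0)$. By \eqref{eq:period}, the same holds near the points $(0,x_j)$.
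\item[\textbf{2.}] \textbf{Non-vanishing.} If $K^2c^{m+1}>1$ and $b$ is slightly larger than $c$, the zero estimate yields a non-zero Taylor
coefficient of weight less than $bH$ at some $(0,x_j)$.
\item[\textbf{3.}] \textbf{Denominators.} At such a point a non-zero coefficient of least weight is a Gaussian integer with a known divisor.
Cauchy's inequality turns this into the lower bound $e^{-(\nu-1)bmH}$ for the maximum of $|\wt P|$ near the point.
\item[\textbf{4.}] \textbf{Conclusion.} The conditions on $K$ are compatible if $a^2<c$. The two bounds conflict if $\nu a-1>(\nu-1)b$. For
$\nu>2$ both inequalities can be satisfied.
\end{enumerate}

Twice we shall count lattice points in a simplex. For fixed $v_0,\dots,v_m>0$ and $N\to\infty$, comparison with the volume gives
\begin{equation}\label{eq:count}
\#\bigl\{n\in\Z_{\ge0}^{m+1}:\ v_0n_0+\dots+v_mn_m<N\bigr\}\sim\frac{N^{m+1}}{(m+1)!\,v_0\cdots v_m},
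\end{equation}
and likewise with $\le$ in place of $<$. We abbreviate $W=(m+1)!\,w_1\cdots w_m$.

\section{Roth's lemma without heights}\label{sec:roth}

\begin{lemma}[Wronskians]\label{lem:wronski}
Let $F_1,\dots,F_r$ be entire functions of one or more variables, linearly independent over $\C$. Then there are partial derivatives
$\Delta_1,\dots,\Delta_r$, each of order less than $r$, such that $\det(\Delta_kF_l)$ is not identically zero.
\end{lemma}

In one variable this determinant is necessarily the ordinary Wronskian, up to sign. The next proposition is the part of Roth's
lemma~\cite{Roth} that involves no arithmetic.

\begin{proposition}\label{prop:roth}
For every $m\ge0$ and $\eps>0$ there is $\Lambda(m,\eps)\ge1$ with the following property. Let $w_k\ge\Lambda(m,\eps)\,w_{k-1}$ for
$1\le k\le m$, let $H>0$, and let $F\in\C[z,e^z][u_1,\dots,u_m]$ be non-zero with $\deg_{u_k}F\le H/w_k$ for all $k$. Then there are a non-zero
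$U\in\C[z,e^z]$ and non-zero polynomials $V_1,\dots,V_m$ in one variable such that
\[
\ind_{(z,u)}F>\eps H\quad\Longrightarrow\quad U(z)\,V_1(u_1)\cdots V_m(u_m)=0 .
\]
\end{proposition}

\begin{proof}
For $m=0$ take $U=F$ and $\Lambda=1$. For $m\ge1$ put $n=\lceil3/\eps\rceil$ and
$\Lambda(m,\eps)=\max\bigl(n,\Lambda(m-1,n^{-2})\bigr)$.

Regard $F$ as a polynomial in $u_m$, and among its coefficients choose a maximal family $F_1,\dots,F_r$ that is linearly independent over
$\C$. Then
\[
F=\sum_{l=1}^rF_l(z,u_1,\dots,u_{m-1})\,G_l(u_m),\qquad (r-1)w_m\le H .
\]
The polynomials $G_l$ are also linearly independent, because each contains a power of $u_m$ that is absent from the others. So their
Wronskian $V_m$ is not zero. By Lemma~\ref{lem:wronski} there are derivatives $\Delta_k$ in $z,u_1,\dots,u_{m-1}$, of order less than $r$,
with $F^*:=\det(\Delta_kF_l)\ne0$. Multiplying the two determinants gives
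\begin{equation}\label{eq:det}
F^*\,V_m=\det\bigl(\Delta_k\,\partial_{u_m}^tF\bigr)_{1\le k\le r,\ 0\le t<r}.
\end{equation}
Since $\deg_{u_k}F^*\le rH/w_k$, the induction hypothesis applies to $F^*$, with $n^{-2}$ and $rH$ in place of $\eps$ and $H$. It provides
$U,V_1,\dots,V_{m-1}$.

Consider a point at which $\ind F>\eps H\ge3H/n$. Each $\Delta_k$ lowers the index by at most $(r-1)w_{m-1}\le H/n$. If $t\le(r-1)/n$, then
$\partial_{u_m}^t$ also lowers it by at most $H/n$. Hence $\lceil r/n\rceil$ columns of \eqref{eq:det} consist of entries of index greater than
$H/n$, and so $\ind(F^*V_m)>n^{-2}rH$. Either $V_m$ vanishes at the point, or $\ind F^*>n^{-2}rH$ and $UV_1\cdots V_{m-1}$ vanishes there.
\end{proof}

\section{The zero estimate}\label{sec:zero}

We prove Theorem~\ref{thm:zero} by contradiction. Suppose that $0\ne P\in A_H$ and that $\wt P$ has index at least $(c+2\eps)H$ at all the
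points $(0,x_j)$. For $N\ge0$ define ideals of $A$ by
\[
I_j(N)=\{G\in A:\ \ind_{(0,x_j)}\wt G\ge N\},\qquad I(N)=\bigcap_jI_j(N).
\]
The ideal $I_j(N)$ contains a power of the maximal ideal of the point $(1,x_j)$. So a polynomial that does not vanish at $(1,x_j)$ is a unit
modulo $I_j(N)$, and $A/I(N)=\prod_jA/I_j(N)$ by the Chinese remainder theorem. The map $G\mapsto\wt G(z,x_j+u)$ sends $Y-1$ to $e^z-1$ and
$X_k-x_{jk}$ to $u_k+z$. These are local coordinates at the origin, so the map induces an isomorphism
\begin{equation}\label{eq:jets}
A/I_j(N)\ \cong\ \C[[z,u]]\big/(\text{monomials of weight}\ge N).
\end{equation}

Under $G\mapsto\wt G$, the derivations $D=Y\partial_Y+\sum_k\partial_{X_k}$ and $\partial_{X_k}$ become $\partial_z$ and $\partial_{u_k}$.
They map $A_H$ into itself. Let $J$ be the ideal generated by the polynomials
\begin{equation}\label{eq:gens}
D^s\partial_X^\beta P\ \in\ A_H\cap I(cH)\qquad(s+w\cdot\beta\le2\eps H),
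\end{equation}
and let $Z\subset\C^{m+1}$ be its zero set. Thus $(e^z,x)\in Z$ if and only if $\ind_{(z,x-z)}\wt P>2\eps H$.

\subsection{The zero set}
Put $\Pi_j=\prod_{k=1}^m(X_k-x_{jk})$.

\begin{lemma}\label{lem:nil}
There is an integer $M\ge1$ such that $(Y-1)^M$ and $\Pi_j^M$ lie in $J+I_j(N)$ for all $j$ and $N$.
\end{lemma}

\begin{proof}
\emph{Step 1: $Y$ takes finitely many values on $Z$.} Apply Proposition~\ref{prop:roth} to $\wt P$, and write $U=\sum_nU_n(e^z)z^n$ with
polynomials $U_n$, not all zero. Let $(y,x)\in Z$ with $y\ne0$. Then $U(z)\prod_kV_k(x_k-z)=0$ for each of the infinitely many solutions of
$e^z=y$. The factors $V_k(x_k-z)$ account for only finitely many of them, so the polynomial $\sum_nU_n(y)z^n$ has infinitely many roots. Hence
$y$ is a common root of the $U_n$.

\emph{Step 2: the fibre $Y=1$.} Write $P=(Y-1)^hP_1$ with $Q(X):=P_1(1,X)\ne0$. Then
\[
h\le H/K\le\eps H\qquad\text{and}\qquad\partial_z^h\partial_u^\beta\wt P(0,x)=h!\,\partial^\beta Q(x).
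\]
If $(1,x)\in Z$, it follows that $Q(u)$, regarded as a function of $(z,u)$, has index greater than $\eps H$ at $(z,x)$ for every $z$.
Proposition~\ref{prop:roth}, applied to $Q(u)$, therefore gives non-zero polynomials $V_1^*,\dots,V_m^*$ such that $\prod_kV_k^*(X_k)$ vanishes
on $Z\cap\{Y=1\}$.

\emph{Step 3: the Nullstellensatz.} Let $S_j$ be the product of the factors $Y-y$, for the values $y\ne1$ of $Y$ on $Z$, and of the factors
$X_k-\xi$, for $1\le k\le m$ and the roots $\xi\ne x_{jk}$ of $V_k^*$. By Steps~1 and~2, both $(Y-1)S_j$ and $\Pi_jS_j$ vanish on $Z$. So their
$M$-th powers lie in $J$, for some $M$ and all $j$. Finally $S_j$ does not vanish at $(1,x_j)$, so it is a unit modulo $I_j(N)$.
\end{proof}

\subsection{Interpolation modulo \texorpdfstring{$J$}{J}}

\begin{lemma}\label{lem:interp}
There is a constant $C\ge0$ such that $A=A_{N+C}+J+I(N)$ for all $N\ge0$.
\end{lemma}

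\begin{proof}
Put $B_j=A/(J+I_j(N))$, so that $A/(J+I(N))=\prod_jB_j$. We have to show that $A_{N+C}$ maps onto this product.

The products $(Y-1)^h(X-x_j)^\alpha$ span $B_j$. Those with $h\ge M$ are zero in $B_j$ by Lemma~\ref{lem:nil}; in the coordinates
\eqref{eq:jets} this means $z^M=0$. Those with $w\cdot\alpha\ge N+Mw_m$ are zero as well, because every monomial of
$\prod_k(u_k+z)^{\alpha_k}$ is then divisible by $z^M$ or has weight at least $N$. So $A_{N+C'}$ maps onto each single $B_j$, where
$C'=M(K+w_m)$.

Now let $E_j=\prod_{l\ne j}\Pi_l^M$. By Lemma~\ref{lem:nil} it is zero in $B_l$ for $l\ne j$. It is a unit in $B_j$, since $x_j$ differs from
the other points in every coordinate. Hence $\sum_jE_jA_{N+C'}$ maps onto $\prod_jB_j$. The $E_j$ do not depend on $N$, and the lemma follows.
\end{proof}

\subsection{Counting dimensions}\label{ss:count}
We remove $J$ from Lemma~\ref{lem:interp} by showing that
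\begin{equation}\label{eq:onto}
A=A_{nH+C}+I(ncH)\qquad(n=0,1,2,\dots).
\end{equation}
For $n=0$ this holds because $I(0)=A$. Assume it for $n$, and multiply it by each of the generators \eqref{eq:gens}. This gives
\[
J\subseteq A_{(n+1)H+C}+I\bigl((n+1)cH\bigr).
\]
As $c<1$, Lemma~\ref{lem:interp} with $N=(n+1)cH$ now yields \eqref{eq:onto} for $n+1$.

By \eqref{eq:onto} we have $\dim A_{nH+C}\ge\dim A/I(ncH)$. As $n\to\infty$, \eqref{eq:count} and \eqref{eq:jets} give
\[
\dim A_{nH+C}\sim\frac{(nH)^{m+1}}{KW},\qquad\dim A/I(ncH)\sim K\,\frac{(ncH)^{m+1}}{W}.
\]
Therefore $K^2c^{m+1}\le1$, contrary to the hypothesis. This proves Theorem~\ref{thm:zero}.\qed

\section{The auxiliary polynomial}\label{sec:aux}

From now on the weights come from positive integers $q_1,\dots,q_m$ through $q_k=e^{mw_k}$. Thus
$q^\beta:=\prod_kq_k^{\beta_k}=e^{m\,w\cdot\beta}$. Put
\[
d_k=\lcm(1,\dots,\fl{w_k})\le e^{2w_k},\qquad P_{h,\alpha}=Y^h\prod_{k=1}^m(q_kd_kX_k)^{\alpha_k}.
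\]
We call a polynomial \emph{admissible} if it is a linear combination of the $P_{h,\alpha}$ with coefficients in $\Z$.

\begin{proposition}[smallness]\label{prop:aux}
Let $\nu>2$ and $0<a<1$, and suppose that
\[
m\ge17,\qquad e^{w_1}\ge40K,\qquad 2\nu^2m^2Ka^{m+1}<1 .
\]
Then for every sufficiently large $H$ there is a non-zero admissible $P\in A_H$ such that
\[
|\wt P(z,u)|\le e^{(m+6-\nu am)H}\qquad\text{for }|z|\le7K,\quad|u_k|\le2Kq_k^{-\nu}\quad(1\le k\le m).
\]
\end{proposition}

\begin{proof}
Let $n_1$ be the number of pairs $(h,\alpha)$ with $Kh+w\cdot\alpha\le H$. Let $\Sigma$ be the set of pairs $(s,\beta)$ with
$s+\nu m\,w\cdot\beta<\nu amH$, and let $n_2=\#\Sigma$. By \eqref{eq:count},
\[
n_1\sim\frac{H^{m+1}}{KW},\qquad n_2\sim\frac{\nu m\,(aH)^{m+1}}{W}.
\]
So for large $H$ we have $H\ge1$ and $2\nu m\,n_2\le n_1\le e^H$.

Put $R=20K$. For $P_{h,\alpha}\in A_H$, the Taylor coefficients of $\wt P_{h,\alpha}(Rz,Ru)$ at the origin are non-negative. Their sum is the
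value at $(1,\dots,1)$, namely
\[
e^{20Kh}\prod_k(40Kq_kd_k)^{\alpha_k}\le e^{20Kh+(m+3)\,w\cdot\alpha}\le e^{(m+3)H}.
\]
Consider $P=\sum\kappa_{h,\alpha}P_{h,\alpha}\in A_H$ with integers $|\kappa_{h,\alpha}|\le e^H$. Then
\begin{equation}\label{eq:norm}
\wt P(Rz,Ru)=\sum_{s,\beta}\lambda_{s,\beta}\,z^su^\beta\qquad\text{with}\qquad\sum_{s,\beta}|\lambda_{s,\beta}|\le e^{(m+5)H}.
\end{equation}
There are more than $e^{n_1H}$ choices with $0\le\kappa_{h,\alpha}\le e^H$. For these, each integer $\fl{e^{\nu mH}\lambda_{s,\beta}}$ takes at
most $e^{(\nu m+m+5)H}+1\le e^{2\nu mH}$ values. Since $2\nu m\,n_2\le n_1$, two choices give the same integers for all $(s,\beta)\in\Sigma$.
Their difference is a non-zero admissible $P$ that satisfies \eqref{eq:norm} and has $|\lambda_{s,\beta}|\le e^{-\nu mH}$ on $\Sigma$.

If $|z|\le1/e$ and $|u_k|\le q_k^{-\nu}$, then $|z^su^\beta|\le e^{-s-\nu m\,w\cdot\beta}$. Summing separately over $\Sigma$ and its complement,
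\[
|\wt P(Rz,Ru)|\le n_2\,e^{-\nu mH}+e^{(m+5)H}e^{-\nu amH}\le e^{(m+6-\nu am)H}.
\]
As $R/e>7K$, this covers the stated polydisc.
\end{proof}

\section{The denominators}\label{sec:den}

\begin{lemma}\label{lem:den}
Let $P\ne0$ be admissible, and let $x\in\C^m$ satisfy $q_kx_k\in\Z[i]$ for all $k$. Let $z^su^\beta$ have least weight among the monomials
occurring in $\wt P(z,x+u)$. Then its coefficient has absolute value at least $q^\beta$.
\end{lemma}

\begin{proof}
Let $\ell_k(t)$ be the Taylor polynomial of $\log(1+t)$ of degree $\fl{w_k}$, so that $d_k\ell_k\in\Z[t]$. Since $P$ is admissible,
\[
G(t,u):=P\bigl(1+t,\ x_1+u_1+\ell_1(t),\ \dots,\ x_m+u_m+\ell_m(t)\bigr)\ \in\ \Z[i][t,q_1u_1,\dots,q_mu_m].
\]
We recover $\wt P(z,x+u)$ from $G$ by the substitution
\[
t\mapsto e^z-1=z+O(z^2),\qquad u_k\mapsto u_k+z-\ell_k(e^z-1)=u_k+O\bigl(z^{\fl{w_k}+1}\bigr).
\]
It turns each monomial $t^su^\beta$ into $z^su^\beta$ plus terms of strictly greater weight. So $\wt P(z,x+u)$ and $G(z,u)$ have the same
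terms of least weight, and the coefficient in question is a non-zero element of $q^\beta\,\Z[i]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:conclusion}

Suppose that $|\pi-p/q|\le q^{-\nu}$ has solutions with arbitrarily large $q$.

\emph{Parameters.} Since $\nu>2$, we can choose $a$ with $1/(\nu-1)<a<1$. Then
\[
\nu a-1-(\nu-1)a^2=(1-a)\bigl((\nu-1)a-1\bigr)>0 .
\]
So there are $c$ and $b=c+2\eps$ with $a^2<c<b<1$ and
\[
\gamma:=\nu a-1-(\nu-1)b>0 .
\]
(For the bound $6.0446$ one may take $\nu=6$, $a=0.5$, $c=0.3$ and $b=0.32$, which gives $\gamma=0.4$.)
Put $K=\fl{c^{-(m+1)/2}}+1$. Then $K^2c^{m+1}>1$, while $Ka^{m+1}\le2(a/\sqrt c)^{m+1}$ decays exponentially in $m$. Fix $m\ge17$ so large that
\[
\gamma m>6,\qquad K\ge1/\eps,\qquad2\nu^2m^2Ka^{m+1}<1 .
\]
Next choose solutions $p_1/q_1,\dots,p_m/q_m$, one after the other, such that the weights $w_k=\frac1m\log q_k$ are $\eps$-separated and
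$e^{w_1}\ge40K$. No $p_k$ is zero, so any two of the points
\[
x_j=\Bigl(\frac{2ijp_1}{q_1},\dots,\frac{2ijp_m}{q_m}\Bigr)\qquad(0\le j<K)
\]
differ in every coordinate. Finally take $H$ and $P$ from Proposition~\ref{prop:aux}.

\emph{Lower bound.} By Theorem~\ref{thm:zero} and Lemma~\ref{lem:den}, for some $j$ the series $\wt P(z,x_j+u)$ has a term
$\lambda z^su^\beta$ with
\[
s+w\cdot\beta<bH\qquad\text{and}\qquad|\lambda|\ge q^\beta .
\]

\emph{Upper bound.} By \eqref{eq:period} we have $\wt P(z,x_j+u)=\wt P(z+2\pi ij,\ x_j-2\pi ij+u)$. On the polydisc $|z|\le1$,
$|u_k|\le q_k^{-\nu}$, the arguments on the right satisfy
\[
|z+2\pi ij|\le7K,\qquad|x_{jk}-2\pi ij+u_k|\le(2j+1)\,q_k^{-\nu}\le2Kq_k^{-\nu}.
\]
Proposition~\ref{prop:aux} and Cauchy's inequality therefore give $|\lambda|\le q^{\nu\beta}e^{(m+6-\nu am)H}$.

\emph{Conclusion.} Since $q^\beta=e^{m\,w\cdot\beta}\le e^{bmH}$, the two bounds imply
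\[
1\le e^{((\nu-1)bm+m+6-\nu am)H}=e^{(6-\gamma m)H}<1 .
\]
This contradiction proves the first assertion of the theorem. It gives $\mu(\pi)\le2\le6.0446$, and $\mu(\pi)=2$ by Dirichlet's theorem.\qed

\appendix

\section{Proof of Lemma~\ref{lem:wronski}}\label{app:wronski}

Let $L_t$ be the span, over the field of meromorphic functions, of the partial derivatives of order at most $t$ of the vector
$(F_1,\dots,F_r)$. As $1=\dim L_0\le\dim L_1\le\dots\le r$, we have $L_t=L_{t+1}$ for some $t<r$. This space is closed under differentiation.
Take its basis in reduced echelon form. A first derivative of a basis vector lies in $L_t$ and vanishes in all pivot positions, so it is zero.
Hence the basis vectors are constant. If $\dim L_t<r$, some non-zero linear form with constant coefficients would vanish on $L_t$, and thus on
$(F_1,\dots,F_r)$, contrary to linear independence. So $\dim L_t=r$, which is the assertion.\qed

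\end{document}
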